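\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbf C}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{theorem}

\begin{document}

\title{Weierstrass divisors of singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a purely transcendental foliation of any rank on a projective manifold, we show that every $q$-jet along a very general leaf comes from a polynomial of degree $o(q)$, and we find the limit distribution of the resulting random Wronskians. We deduce versions for such foliations of theorems of Mumford--Neeman and Brunella, and an extension of Bost's algebraicity theorem.
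\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold, $A$ an ample line bundle and $\cF$ a singular foliation of rank $r$ on $X$. A section of $A^k$ has a Taylor expansion along each leaf. The expansions of order $q$ lie in a sheaf of jets, which Esteves \cite{E} showed to be algebraic and, under a Frobenius condition, to extend over the singularities. This sheaf has rank $N=\binom{q+r}{r}$, so any $N$ sections have a Wronskian. Its zeros form a \emph{Weierstrass divisor}. For a family of curves one gets the Weierstrass points of the fibers, and for a foliation of the plane one gets Pereira's extactic curves \cite{P}.

When is the Wronskian nonzero? If $r=1$, it is enough that the sections be linearly independent on a leaf. If $r>1$, this is an interpolation problem, and counting dimensions does not solve it.

And where do the divisors accumulate as $q$ grows? On a compact Riemann surface, Mumford and Neeman \cite{N} showed that Weierstrass points equidistribute for the Bergman measure. A leaf, however, is usually noncompact. It may be dense and run into the singularities, and it has no Jacobian to work with.

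We address both questions in every rank, with no hypothesis on the singularities. Recall that $\cF$ is \emph{purely transcendental} if no algebraic curve tangent to $\cF$ passes through a very general point. Every foliation that is not algebraically integrable is the pullback of such a foliation by a rational map \cite{LPT}. Fix $\e>0$ and put $k=\lceil\e q\rceil$. We prove the following.

\begin{enumerate}
\item $\cF$ is purely transcendental if and only if, for every $\e$ and all large $q$, the sections of $A^k$ generate the $q$-jets along the leaf at a general point (Theorem~\ref{interp}).
\item In that case the normalized Weierstrass divisors of $N$ random sections converge almost surely to a current $\Theta_\e$. Its potential at a point is given by an explicit formula involving only the leaf through that point (Theorem~\ref{equi}).
\item As $\e\to0$, the potentials decrease to the weight of an intrinsic metric of the leaves, the capacity metric. Either this metric vanishes almost everywhere, or it varies plurisubharmonically and $\Theta_\e$ tends to its curvature. A single leaf with a bounded strictly plurisubharmonic function forces the second case (Theorem~\ref{dich}).
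\item If $r=1$, then on every nonalgebraic leaf the Weierstrass points equidistribute for the Bergman measure, as $q\to\infty$ and then $\e\to0$ (Theorem~\ref{leaf}).
\end{enumerate}

Two algebraicity criteria follow. First, let $C$ be a complete curve through a very general point, avoiding the singularities. If $T_\cF|_C$ has a subbundle of degree greater than $K_\cF\cdot C$, then the leaves contain algebraic curves (Corollary~\ref{curves}). The criteria of Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP} require positivity of a global subsheaf of $T_X$, whereas our subbundle need only exist on $C$.

Second, suppose $\cF$ is defined over a number field and is $p$-closed for almost all primes. Ekedahl, Shepherd-Barron and Taylor conjectured that its leaves are algebraic, and Bost \cite{Bo} proved this for Liouville leaves. We show that every subfoliation with Liouville leaves lies in the algebraic part of $\cF$ (Corollary~\ref{bost}). The subfoliation need not be $p$-closed, and the leaves of $\cF$ need not be Liouville.

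The main tool is Proposition~\ref{ext}, which extends a quasi-plurisubharmonic function with a pole from a leaf to all of $X$, with arbitrarily small loss. For closed subvarieties, extension theorems are known \cite{CGZ}. Our difficulty is that a leaf is not closed.

Several ideas come from earlier work. Etesse \cite{Et} applied generalized Wronskians to foliations of higher rank. The differentiation argument in Theorem~\ref{interp} adapts that of Ein, K\"uchle and Lazarsfeld \cite{EKL}, and the weights in Corollary~\ref{curves} are those of Ando's inequality for contractible curves \cite{An}. Bost and Chambert-Loir \cite{BC} bounded leading Taylor coefficients along an analytic curve by its capacity; Proposition~\ref{balls} supplies the converse bound for leaves. B\l ocki and Zwonek \cite{BZ} related such coefficients on domains to the Azukawa metric. We count volumes as in \cite{BB} and \cite{W}, and pass to random sections as in \cite{SZ}. Statement (3) is modeled on Brunella's theorem \cite{Br}, which concerns the Poincar\'e metric in rank one.

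Our limits are iterated and our linear series are random. We claim nothing about the Wronskians of the complete series $|A^k|$.

Section 2 introduces Wronskians and Green functions. Section 3 contains the extension result, and Section 4 the interpolation theorem. The limits are computed in Section 5, and Section 6 treats foliations over number fields.

\section{Wronskians and Green functions}

Throughout, $X$ is connected of dimension $n$, and $\cF$ is given by a saturated involutive subsheaf $T_\cF\subset T_X$ of rank $r$, with $0<r<n$. Its singular set $Z$ has codimension at least two. The leaves are those in $X^0:=X-Z$, and $K_\cF:=(\bigwedge^rT_\cF)^*$.

We give $A$ a smooth metric with curvature $\w>0$, and give $H_k:=H^0(X,A^k)$ the $L^2$ norm. Put $dd^c:=(i/\pi)\partial\bar\partial$. We write psh for plurisubharmonic, and call a quasi-psh function $u$ \emph{$\e\w$-psh} if $dd^cu\geq-\e\w$.

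Given $x\in X^0$, we denote its leaf by $L$. We use coordinates $(t,y)\in\CC^r\times\CC^{n-r}$ centered at $x$, in which the plaques are the level sets of $y$. We use a frame $e$ of $A$ near $x$ with $|e|=\exp(-\varphi)$, where $\varphi\geq0$ and $\varphi(x)=0$.

\begin{construction}(\emph{Wronskians})
Put
$$N:=\binom{q+r}{r},\qquad D:=\binom{q+r}{r+1}=\frac{qN}{r+1}.$$
On $X^0$, the bundle $J^q(A^k)$ of $q$-jets along the leaves is filtered, with quotients $\mathrm{Sym}^jT_\cF^*\otimes A^k$ for $0\leq j\leq q$. So it has rank $N$ and determinant $K_\cF^D\otimes A^{kN}$. The exterior product of the jets of $s_1,\dots,s_N\in H_k$ is a section $W(s_1,\dots,s_N)$ of this line bundle, and it extends over $Z$. In a chart it is $\det(\partial_t^\alpha s_i/\alpha!)$, where $|\alpha|\leq q$.
\end{construction}

\begin{construction}\label{energy}(\emph{Energy})
Call $\rho\colon\CC^r\to[-\infty,\infty)$ \emph{homogeneous} if it is upper semicontinuous and $\rho(c\xi)=\rho(\xi)+\log|c|$. Call it \emph{continuous} if it is finite and continuous off the origin.

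Let $P_j$ be the space of forms of degree $j$ on $\CC^r$, and $d_j$ its dimension. Let $\vol$ be Lebesgue measure on the coefficients. Put
$$B_j(\rho):=\{P\in P_j: |P|\leq\exp(j\rho)\}.$$
For continuous $\rho$ there is a finite limit
$$\cE(\rho):=\lim_{j\to\infty}\frac{r}{2jd_j}\log\vol B_j(\rho).$$
Indeed, for $\rho=\log\max|\xi_i|$ the limit is zero, because $B_j(\rho)$ lies between the unit balls of $\ell^1$ and $\ell^2$. And by \cite[Theorem A]{BB}, applied to $\cO(1)$ on $\mathbf P^{r-1}$, the difference of the sequences attached to two continuous functions converges.

For any homogeneous $\rho$, let $\cE(\rho)$ be the infimum of $\cE$ over the continuous majorants of $\rho$. Then $\cE$ is increasing, and
\begin{equation}\label{rule}
\cE(\rho+c)=\cE(\rho)+rc,\qquad \cE(\rho\circ g)=\cE(\rho)+\log|\det g|
\end{equation}
for $c\in\mathbf R$ and $g\in GL_r(\CC)$. The second rule holds because $g$ acts on $P_j$ with determinant $(\det g)^{jd_j/r}$. By Dini's lemma, $\cE$ commutes with decreasing limits.
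\end{construction}

\begin{construction}\label{green}(\emph{Green functions})
Let $x\in X^0$ and $\e\geq0$. Consider the $\e\w$-psh functions $u\leq0$ on $L$ with $u\leq\log|t|+O(1)$ near $x$, allowing $u\equiv-\infty$. The Schwarz lemma for $u+\e\varphi$ gives
\begin{equation}\label{schwarz}
u\leq\log|t|+C(1+\e)
\end{equation}
on a fixed ball. Hence there is a largest such function, $g_x^\e$.

The function $(u+\e\varphi)(\tau\xi)-\log|\tau|$ extends over $\tau=0$ as a psh function of $(\tau,\xi)$. Its restriction to $\tau=0$ is the homogeneous function
$$\rho_u(\xi):=\limsup_{\tau\to0,\ \xi'\to\xi}\big(u(\tau\xi')-\log|\tau|\big),$$
which is intrinsically defined on $T_xL$. Put $a_x^\e:=\rho_{g_x^\e}$.

As $\e$ decreases to $0$, the $g_x^\e$ decrease to $g_x^0$. Also the $a_x^\e$ decrease to $a_x^0$, because two psh functions that agree off $\tau=0$ are equal.

The function $\exp a_x^0$ is the Azukawa metric \cite{Az} of $L$. By \eqref{rule}, the formula
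$$\|\partial_{t_1}\wedge\dots\wedge\partial_{t_r}\|_x:=\exp\psi(x),\qquad\psi(x):=\cE(a_x^0),$$
defines a seminorm on $\bigwedge^rT_xL$. We call it the \emph{capacity metric}. It depends only on the complex structure of $L$. For $r=1$ it is the logarithmic capacity \cite{S}, which is nonzero exactly when $L$ has a Green function.
\end{construction}

\section{Free points and extension}

\begin{definition}\label{free}
A point $x\in X^0$ is \emph{free} if for each $\eta>0$ there is an $\eta\w$-psh function $G\leq0$ on $L$ with $G=\log|t|+O(1)$ near $x$.
\end{definition}

It is enough that $G\leq\log|t|+O(1)$ and that $G$ be bounded on a small sphere about $x$. Indeed, inside the sphere we may then replace $G$ by $\max(G,\log|t|-C)$.

\begin{example}\label{hyp}
Suppose $L$ has a bounded psh function $h$ that is strictly psh near $x$. Let $\theta$ be a cutoff function with small support, equal to $1$ near $x$. Then $G:=Ch+\theta\log|t|-C'$ is negative and psh for suitable constants. So $x$ is free and $\psi(x)>-\infty$.
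\end{example}

\begin{example}\label{rankone}
If $r=1$ and $L$ is not algebraic, every $x\in L$ is free. Indeed, the restriction of $H_k$ to $L$ has dimension at least $ck^2$. So for large $k$ there is $s\in H_k$, with $|s|\leq1$, whose order at $x$ along $L$ is a finite number $j\geq k/\eta$. Take $G:=(1/j)\log|s|$.
\end{example}

\begin{proposition}\label{ext}
Let $x$ be a free point, $0\leq\e<\e'$ and $\eta>0$. Then there are a continuous homogeneous function $\rho\geq a_x^\e-\eta$, an integer $m\geq1$ and an $\e'\w$-psh function $U\leq0$ on $X$ such that, near $x$,
\begin{equation}\label{pole}
\rho(t)\leq U(t,y)\leq\max\Big(\log|t|,\frac1m\log|y|\Big)+O(1).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\eta\leq1$, and it is enough to obtain $\rho\geq a_x^\e-6\eta$. Fix $\e<\e_1<\e_2<\e'$.

\emph{Step 1: smoothing on the leaf.} Put $u:=\max(g_x^\e,G)$, where $G$ is an $\e_1\w$-psh function as in Definition~\ref{free}. Fix a small closed ball $\Delta\subset L$ about $x$, and $T_0>0$ with $u>-T_0$ near $\partial\Delta$. Outside $\Delta$, replace $u$ by $\max(u,-T_0)$.

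We claim that on any relatively compact open set $M\subset L$ containing $\Delta$ there is an $\e_2\w$-psh function $v$, smooth off $x$, such that
\begin{equation}\label{v}
u-3\eta\leq v\leq-\eta,\qquad v=\rho_v(t)+o(1)\ \text{ as }t\to0,
\end{equation}
with $\rho_v$ continuous. In particular, $\rho_v\geq a_x^\e-3\eta$.

Let $\lambda:=\theta\log|t|$, where the cutoff $\theta$ is supported in $\Delta$. On the blowup of $L$ at $x$, the current $dd^c\lambda$ is the exceptional divisor plus a smooth form $\beta$. The form $C\w+\beta$ is positive for large $C$. The function $u-\lambda$ is bounded, so it extends to a $(\e_1\w+\beta)$-psh function on the blowup.

Now, a bounded quasi-psh function is, on relatively compact sets, a decreasing limit of smooth functions with arbitrarily small loss of positivity \cite[Theorem 2]{BK}. So near the preimage of $\overline M$ there are smooth functions $h_i$ decreasing to $u-\lambda$, with
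$$dd^ch_i\geq-\e_1\w-\beta-\delta_i(C\w+\beta),\qquad\delta_i\downarrow0.$$
Then $v:=\lambda+h_i/(1+\delta_i)-2\eta$ proves the claim for large $i$. The upper bound in \eqref{v} follows from Dini's lemma.

\emph{Step 2: cutting off on the leaf.} Choose an $\w$-psh function $f\leq0$ on $X$, smooth on $X^0$ and tending to $-\infty$ at $Z$. (Use sections of a power of $A$ that cut out $Z$.) Choose $\kappa>0$ with $\e_2+2\kappa<\e'$ and $\kappa f(x)\geq-\eta$. Let $\mu$ be a smooth convex function that is zero exactly on $(-\infty,-1]$ and is the identity on $[1,\infty)$.

Put $T:=T_0+5$, take $S$ so large that $\kappa f+S-T>1$ on $\Delta$, and set
$$b:=\mu(\kappa f+S)-S,\qquad b':=\mu(\kappa f+S-T)-S.$$
These functions are smooth and $\kappa\w$-psh on $X$. We have $b\leq0$ and $b(x)\geq-\eta$. The difference $b-b'$ is nonnegative, equals $T$ on $\Delta$, and is flat at its zeros. Its support $Y$ is a compact subset of $X^0$.

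Give $X^0$ a complete Riemannian metric. Then $L$ is complete. Cover $Y$ by finitely many foliated charts with plaques of bounded diameter, and let $\theta_i$ be a subordinate partition of unity near $Y$. For $z\in L$ in the $i$-th chart, let $R_i(z)$ be the distance in $L$ from $x$ to the plaque through $z$. Put $R:=\sum\theta_iR_i$.

Each $R_i$ is locally constant on $L$, and differs from $\mathrm{dist}_L(x,\cdot)$ by a bounded amount. Since $\sum\theta_i=1$ near $Y$, the first and second derivatives of $R$ are bounded on $L\cap Y$, and so is $R-\mathrm{dist}_L(x,\cdot)$.

Let $\chi:=\chi_0(R/R_0)$, where $\chi_0$ is a compactly supported cutoff equal to $1$ on $[0,1]$, and $R_0$ is large. On $L$, put
$$g_0:=-\chi^3(b-b').$$
Then $g_0$ has compact support, equals $-T$ on $\Delta$, and has vanishing $2$-jet at each of its zeros. Moreover,
$$b+g_0=(1-\chi^3)b+\chi^3b'$$
is $2\kappa\w$-psh for large $R_0$, because the terms involving derivatives of $\chi$ are $O(1/R_0)$.

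Now choose $M$ containing $\supp g_0$, and $v$ as in Step 1. Let $g$ be equal to $v$ on $\Delta$, and to a regularized maximum of $v$ and $g_0$ on $M-\Delta$. We use a regularized maximum that exceeds the maximum by at most $\eta/3$, and equals it when the arguments differ by at least $\eta/3$. The two definitions agree near $\partial\Delta$, by the choice of $T$.

Where $g_0>-2\eta/3$ we have $g=g_0$, and elsewhere $g\leq-\eta/3$. Thus $g\leq0$ has compact support in $M$, is smooth off $x$, and has vanishing $2$-jet at its zeros. Also, $b+g$ is $(\e_2+2\kappa)\w$-psh.

\emph{Step 3: leaving the leaf.} Being relatively compact in $L$, the set $M$ is an embedded submanifold of $X$. Shrink it slightly, keeping $\supp g$ inside. Take a Riemannian metric on $X$ that is Euclidean in $(t,y)$ near $x$. Let $V$ be the tube of small radius $\delta$ over $M$, with projection $\pi\colon V\to M$ and normal distance $\nu$. Near $x$ we have $\pi=t$ and $\nu=|y|$.

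Consider the form
$$\Omega:=dd^c(b+g\circ\pi)+\e'\w.$$
Along $M-\{x\}$ it is positive on $T_M$. At the zeros of $g$ it is positive on all of $T_X$. Near $x$, where $\pi$ is holomorphic, it dominates the smooth form $dd^cb-\e_2\pi^*\w+\e'\w$, which is positive on $T_M$.

On the other hand, along $M$ the form $dd^c\nu^2$ is semipositive with kernel $T_M$. So there is a smooth function $\zeta\geq0$, with compact support in $\{g<0\}$, such that adding $\zeta\,dd^c\nu^2$ makes the above forms positive along $M$. Put
$$\tilde g:=g\circ\pi+(\zeta\circ\pi)\nu^2.$$
After decreasing $\delta$, we have $\tilde g\leq0$, and $b+\tilde g$ is $\e'\w$-psh on $V$.

Next we construct a function $\ell\leq0$ on $V$ with
$$dd^c\ell\geq-C\w,\qquad\ell=\log\nu+O(1),\qquad\ell=0\ \text{ where }\nu\geq\delta/2.$$
Cover $\overline M$ by finitely many small open sets $M_i\subset L$, each cut out in a chart by transverse coordinates $y_i$. For small $\delta$ we have $\log|y_i|=\log\nu+O(1)$ over $M_i$. Take cutoffs $\vartheta_i$ supported in the $M_i$, with $\max\vartheta_i=1$ on $M$, and put
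$$\ell_0:=\max_i\big(\log|y_i|+C_1\vartheta_i\circ\pi\big)-C_2.$$
For large $C_1$ the $i$-th term does not contribute near the boundary of its domain, so $\ell_0$ is quasi-psh. For large $C_2$ it is negative. Let $\ell:=\ell_0$ where $\nu\leq\delta/4$, and $\ell:=\max(\ell_0,\sigma(\nu))$ elsewhere. Here $\sigma\leq0$ is smooth, vanishes beyond $\delta/2$, and is very negative near $\delta/4$.

Choose $m$ so large that $b+\ell/m$ is $\e'\w$-psh. The function $\max(\tilde g,\ell/m)$ vanishes outside a compact subset of $V$. Extend it by zero, and put
$$U:=b+\max(\tilde g,\ell/m).$$
Then $U\leq0$ is $\e'\w$-psh on $X$. By \eqref{v}, it satisfies \eqref{pole} with $\rho:=\rho_v-3\eta$.
\end{proof}

Let $H_{k,j}(x)\subseteq H_k$ be the space of sections vanishing to order at least $j$ at $x$ along $L$. Let $B_{k,j}\subseteq P_j$ be the image of its unit ball under the map taking a section to its Taylor term of degree $j$.

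\begin{proposition}\label{balls}
Let $x\in X^0$.
\begin{enumerate}
\item We have $B_{k,j}\subseteq Ck^{n/2}B_j(a_x^{k/j})$ for all $k,j\geq1$.
\item Let $x$ be free, $0\leq\e<\e'$ and $\eta>0$. Then there are $j_0$ and a continuous homogeneous $\rho\geq a_x^\e-\eta$ such that $B_j(\rho)\subseteq B_{k,j}$ whenever $j\geq j_0$ and $k\geq\e'j$.
\item For fixed $j$, the sets $B_{k,j}$ contain a fixed neighborhood of $0$ for all large $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s\in H_{k,j}(x)$ and $|s|\leq1$, then $(1/j)\log|s|\leq g_x^{k/j}$ on $L$. So (1) follows from the standard bound $\sup|s|\leq Ck^{n/2}\|s\|$.

For (2), apply Proposition~\ref{ext} with $(\e+\e')/2$ in place of $\e'$. Let $\Psi\leq0$ be a quasi-psh function on $X$, smooth off $x$ and equal to $\log|(t,y)|$ near $x$. Put
$$c:=r+m(n-r)+1,\qquad\Phi:=jU+c\Psi.$$
If $j$ is large and $k\geq\e'j$, then $k\w+dd^c\Phi+\mathrm{Ric}(\w)\geq\w$.

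Let $P\in B_j(\rho)$. Put $\sigma:=\theta P(t)e^{\otimes k}$, where the cutoff $\theta$ is $1$ near $x$ and is supported where \eqref{pole} holds. Then $|\sigma|\leq1$ and $|\bar\partial\sigma|\leq C\exp\Phi$. By the $L^2$ theorem of H\"ormander and Demailly \cite[Chapter VIII]{D}, there is $h$ with
$$\bar\partial h=\bar\partial\sigma,\qquad\int_X|h|^2\exp(-2\Phi)\,\w^n\leq C.$$
These constants are independent of $j$, $k$ and $P$. So $s:=\sigma-h$ lies in $H_k$ and has norm at most $C$.

Near $x$ the section $h$ is holomorphic. On the polydisc with center $(t,0)$ and radii $|t|$ and $|t|^m$, we have $\Phi\leq(j+c)\log|t|+O(1)$. The mean value inequality then gives
$$h(t,0)=O\big(|t|^{j+c-r-m(n-r)}\big)=O(|t|^{j+1}).$$
Thus $P/C\in B_{k,j}$. So $B_j(\rho-\eta)\subseteq B_{k,j}$ for large $j$, which proves (2) since $\eta$ is arbitrary.

The same argument with $\Phi:=(n+j+1)\Psi$ proves (3).
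\end{proof}

\section{Interpolation}

\begin{theorem}\label{interp}
The following statements are equivalent:
\begin{enumerate}
\item The foliation $\cF$ is purely transcendental.
\item Some point of $X^0$ is free.
\item For each $\e>0$ and all large $q$, some $N$ sections in $H_{\lceil\e q\rceil}$ have nonzero Wronskian of order $q$.
\item Every point outside a countable union of proper algebraic subsets is free.
\end{enumerate}
Furthermore, if $x$ is free and $\e>0$, then $H_k\to J^q(A^k)_x$ is onto for all large $q$ and all $k\geq\e q$.
\end{theorem}

\begin{proof}
The last assertion follows from parts (2) and (3) of Proposition~\ref{balls}. So (2) implies (3).

Assume (3). For each $\e=1/i$ choose one large $q$, and let $x$ avoid the common zeros of the corresponding Wronskians. Take sections $s_\alpha$ whose $q$-jets at $x$ are the monomials $t^\alpha$ of degree $q$. The functions $(1/2q)\log\sum|s_\alpha|^2-C$ show that $x$ is free. So (4) holds.

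Assume (4), and let $\Gamma$ be an irreducible algebraic curve tangent to $\cF$ through a free point $x$. Choose $P\in P_q$ not vanishing on the tangent line of some branch of $\Gamma$ at $x$. A section of $A^k$ with $q$-jet $P$ is nonzero on $\Gamma$, and vanishes on that branch to order at least $q$. So $q\leq k\,A\cdot\Gamma$, which is false for small $\e$. Thus (1) holds.

It remains to show that (1) implies (2). Work in a small chart, with variable point $x'=(t',y')$. Given integers $\lambda,k\geq1$, there are finitely many holomorphic families $s_{x'}\in H_{k,\lambda k}(x')$ that span these spaces outside a proper analytic subset. Each family gives a function
$$S(x';t):=s_{x'}(t,y')/e^{\otimes k}.$$
Let $\Sigma_\lambda$ be the countable set of these functions, for all $k$.

For each finite subset of $\Sigma_\lambda$, consider its common zeros in the fiber over $x'$. Their dimension at $t=t'$ is constant for $x'$ outside a proper analytic subset. Choose $x$ outside all the countably many subsets mentioned so far, and on no algebraic curve tangent to $\cF$. Center the chart at $x$, and set $y'=0$.

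Fix $\lambda$. The ideal generated by $\Sigma_\lambda$ in the ring of germs at $(t',t)=(0,0)$ is generated by a finite subset. We claim that its zero set meets $\{t'=0\}$ only at the origin. Granting this, finitely many sections $s_i\in H_{k_i,\lambda k_i}(x)$, with $|s_i|\leq1$, have an isolated common zero at $x$ in $L$. Then
$$G:=\max_i\frac1{\lambda k_i}\log|s_i|$$
is $(1/\lambda)\w$-psh, is at most $\log|t|+O(1)$, and is bounded on a small sphere. As $\lambda$ is arbitrary, $x$ is free.

Suppose the claim fails. By the choice of $x$, the fibers of the zero set then have positive dimension at all nearby points of the diagonal $t=t'$. So some irreducible component $\mathcal Y$ strictly contains the diagonal. The germ $\mathcal Y\cap\{t'=0\}$ has positive dimension, so it contains an irreducible germ of curve $Y\subset L$.

Let $s\in H_{k,(\lambda+1)k}(x)$. Extend it to a family whose function $S$ vanishes to order $(\lambda+1)k$ on the diagonal. For $|\alpha|\leq k$, the derivative $\partial_{t'}^\alpha S$ comes from a family in the spaces $H_{k,\lambda k}(x')$. So it vanishes on $\mathcal Y$.

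Since $\mathcal Y$ contains the diagonal, the projection $(t',t)\mapsto t$ is a submersion at general points of $\mathcal Y$. There the fields $\partial/\partial t'_i$ span the normal space of $\mathcal Y$, and hence $S$ has multiplicity at least $k$. By continuity this holds at every point of $\mathcal Y$. Therefore $s|_L$ has multiplicity at least $k$ along $Y$.

Let $(R,\mathfrak m)$ be the localization of $\cO_{L,x}$ at the ideal of $Y$, a regular local ring. We have shown that $H_{k,(\lambda+1)k}(x)$ maps into $\mathfrak m^k$. So
\begin{equation}\label{count}
\dim\mathrm{Im}(H_k\to R/\mathfrak m^k)=O(k^r).
\end{equation}

Let $V\subseteq X$ be the Zariski closure of $Y$. Let $d$ be its dimension, $I\subset\cO_{X,x}$ its ideal in the algebraic local ring, and $c$ the height of $IR$. The germ $V\cap L$ has a component of dimension $r-c$. If $r-c\geq d$, a branch of $V$ lies in $L$. Then $V$ is tangent to $\cF$, contrary to the choice of $x$. So $d+c\geq r+1$.

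Choose $f_1,\dots,f_c\in I$ forming a regular sequence in $R$. Complete them to a system of parameters, generating an ideal $\mathfrak q\supseteq\mathfrak m^l$. Choose also $h_1,\dots,h_d\in\cO_{X,x}$ algebraically independent on $V$. Every nonzero polynomial in the $h_i$ is a unit of $R$.

The graded ring of $\mathfrak q$ is a polynomial ring over $R/\mathfrak q$. So a nonzero polynomial in the $h_i$ and $f_i$ of degree less than $\lfloor k/l\rfloor$ does not lie in $\mathfrak m^k$. Write these functions as quotients of sections of some $A^{k_0}$, with a common denominator not vanishing at $x$. For $k$ divisible by $k_0$, clearing denominators shows that the dimension in \eqref{count} is at least a constant times $k^{d+c}$. This is a contradiction.
\end{proof}

\begin{corollary}\label{curves}
Let $\cF$ be purely transcendental. Let $\gamma\colon C\to X$ be a map from a smooth connected projective curve whose image contains a free point. Put $T:=\gamma^*T_\cF/\mathrm{torsion}$. Then every subbundle $E\subseteq T$ satisfies
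$$\deg E+\deg T\leq0.$$
In particular, if $\gamma(C)\subset X^0$, then $\deg E\leq K_\cF\cdot C$.
\end{corollary}

\begin{proof}
At a point of $C$ mapping to $X^0$, choose leaf coordinates $(t',t'')$ with $E=\{dt''=0\}$. Give $t'$ weight $1$ and $t''$ weight $2$. The ideal spanned by the monomials of weight greater than $q$ does not depend on this choice. It defines a quotient of $\gamma^*J^q(A^k)$, say of rank $N'$, with determinant
$$(\det E)^{-D'}\otimes(\det T/E)^{-D''}\otimes\gamma^*A^{kN'},\qquad D'\sim2D''\sim\frac{qN'}{r+1}.$$
For $k=\lceil\e q\rceil$ and large $q$, Theorem~\ref{interp} gives $N'$ sections whose determinant in this quotient is nonzero.

This determinant has no poles at the points mapping to $Z$. Indeed, near such a point choose sections $v_1,\dots,v_r$ of $T_\cF$ inducing a frame of $T$. At nearby points their flows give leaf coordinates, in which the Taylor coefficients of $s$ are the functions $\gamma^*(v_1^{\alpha_1}\cdots v_r^{\alpha_r}s)/\alpha!$. These are holomorphic on $C$, and remain so after a holomorphic linear change of coordinates adapted to $E$.

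So the displayed line bundle has nonnegative degree. Letting $q\to\infty$ and then $\e\to0$, we get $2\deg E+\deg(T/E)\leq0$.
\end{proof}

\section{Weierstrass divisors}

\begin{theorem}\label{equi}
Let $\cF$ be purely transcendental and $\e>0$. For each $q$, let $W_q$ be the Wronskian of $N$ independent standard Gaussian vectors of $H_k$, where $k=\lceil\e q\rceil$. Then, almost surely, the currents $D^{-1}[W_q=0]$ converge on $X$ to a closed positive current
$$\Theta_\e\in c_1(K_\cF)+(r+1)\e\,c_1(A).$$
In each foliated chart, $\Theta_\e=(r+1)\e\w+dd^c\psi_\e$, where
$$\psi_\e(x):=(r+1)\int_0^1s^r\,\cE\big(a_x^{\e/s}\big)\,ds.$$
\end{theorem}

\begin{proof}
Let $W_I$ run over the Wronskians of the $N$-element subsets of an orthonormal basis of $H_k$. In a chart, using the metric of $A$, put
$$w_q:=\frac1{2D}\log\sum_I|W_I|^2.$$
We first show that $w_q(x)\to\psi_\e(x)$ at each free point $x$.

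By the Cauchy--Binet formula, $\sum|W_I(x)|^2$ is the Gram determinant of the Taylor coefficients, viewed as linear forms on $H_k$. Orthogonalizing degree by degree, we get
$$\sum_I|W_I(x)|^2=\prod_{j=0}^q\frac{d_j!}{\pi^{d_j}}\vol B_{k,j}.$$
The factor with $j=0$ has logarithm $O(\log k)$. So
$$w_q(x)=\sum_{j=1}^q\frac{jd_j}{rD}\,\cE_{k,j}+o(1),\qquad
\cE_{k,j}:=\frac r{2jd_j}\log\Big(\frac{d_j!}{\pi^{d_j}}\vol B_{k,j}\Big).$$
By Proposition~\ref{balls} and \eqref{schwarz}, for large $q$ and $1\leq j\leq q$,
$$-C\leq\cE_{k,j}\leq C(1+k/j).$$

Fix $s\in(0,1)$ and put $j:=\lceil sq\rceil$. If $0\leq\e_1<\e/s<\e_2$, Proposition~\ref{balls} also gives
$$\cE(a_x^{\e_1})\leq\liminf\cE_{k,j}\leq\limsup\cE_{k,j}\leq\cE(a_x^{\e_2}).$$
A monotone function has countably many jumps. So $\cE_{k,j}\to\cE(a_x^{\e/s})$ for almost every $s$. Furthermore, $qjd_j/(rD)$ tends to $(r+1)s^r$ and is at most $C(j/q)^r$. By dominated convergence, $w_q(x)\to\psi_\e(x)$, and the limit is finite.

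Subtracting the local weights of a fixed smooth metric on $K_\cF$, we may regard the $w_q$ as functions on $X$. They are $C\w$-psh for a fixed $C$, so the functions $w_q-\sup w_q$ are relatively compact in $L^1(X)$. Almost every point is free, by Theorem~\ref{interp}. Hence the $w_q$ are bounded above and converge in $L^1(X)$ to a quasi-psh function $\psi_\e^*$. By Hartogs' lemma, $\psi_\e\leq\psi_\e^*$ at the free points. Equality holds outside a pluripolar set, because negligible sets are pluripolar \cite{BT}.

At a point where some $W_I$ is nonzero, $|W_q|^2/\sum|W_I|^2$ is distributed as $|\det|^2$ of a standard complex Gaussian matrix of size $N$. That is a product of independent Gamma variables with parameters $1,\dots,N$. Its logarithm therefore has $L^2$ norm $O(N\log N)$. So
$$\mathbf E\,\Big\|\frac1D\log|W_q|-w_q\Big\|_{L^1(X)}^2=O\Big(\frac{\log^2q}{q^2}\Big).$$
The right side is summable. Thus $D^{-1}\log|W_q|\to\psi_\e^*$ in $L^1(X)$ almost surely, and the Poincar\'e--Lelong formula finishes the proof.
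\end{proof}

\begin{theorem}\label{dich}
Let $\cF$ be purely transcendental. Then exactly one of the following holds:
\begin{enumerate}
\item The capacity metric vanishes at every free point.
\item Outside a pluripolar set, the capacity metric is nonzero and its dual agrees with a singular metric on $K_\cF$ whose curvature $\Theta$ is a closed positive current on $X$. Furthermore, $\Theta_\e\to\Theta$ as $\e\to0$.
\end{enumerate}
Any foliation having a leaf with a bounded psh function that is strictly psh near some point is purely transcendental and satisfies {\rm(2)}.
\end{theorem}

\begin{proof}
By Constructions~\ref{energy} and~\ref{green} and monotone convergence, $\psi_\e$ decreases to $\psi$ at the free points as $\e\to0$. So the $\psi_\e^*$ decrease as well. If $\sup_X\psi_\e^*\to-\infty$, then (1) holds.

Otherwise the $\psi_\e^*$ converge in $L^1(X)$ to a quasi-psh function $\psi^*$. The corresponding metric on $K_\cF$ has curvature $\lim\Theta_\e\geq0$. Taking $\e=1/i$, we see that $\psi=\psi^*>-\infty$ outside a pluripolar set. So (2) holds.

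The last assertion follows from Example~\ref{hyp} and Theorem~\ref{interp}.
\end{proof}

The \emph{Bergman measure} of a Riemann surface $L$ is $\beta_L:=\sum(i/2)\,\alpha\wedge\bar\alpha$, where $\alpha$ runs over an orthonormal basis of the square integrable holomorphic $1$-forms. If $L$ has a Green function, Suita's formula \cite{S} says that $dd^c\psi=2\beta_L$.

\begin{theorem}\label{leaf}
Let $r=1$, and let $L$ be any nonalgebraic leaf. Almost surely, the measures $N^{-2}[W_q|_L=0]$ converge on $L$ to a measure $\mu_\e$. Furthermore, $\mu_\e\to\beta_L$ as $\e\to0$. Both limits are tested against continuous functions with compact support in $L$.
\end{theorem}

\begin{proof}
All points of $L$ are free, by Example~\ref{rankone}. So the proof of Theorem~\ref{equi} applies in $L^1_{\rm loc}(L)$. As $D\sim N^2/2$, it gives
$$\mu_\e=\e\w+\tfrac12dd^c\psi_\e.$$
If $L$ has a Green function, monotone convergence and Suita's formula finish the proof.

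Suppose it has none. Let $\Omega\Subset L$ be a smoothly bounded domain, with Green function $G\leq0$ and capacity weight $\psi_\Omega$. For a measure $\nu$ on $\Omega$, let $G\nu$ be its potential, and put $\|\nu\|^2:=-\int G\nu\,d\nu$. Set
$$Q_\nu(x):=\psi_\Omega(x)-2G\nu(x)-\|\nu\|^2,\qquad V(x):=\max_{0\leq\nu\leq\e\w}Q_\nu(x).$$
Let $\nu_x$ be the maximizer.

We claim that $V$ is the function $\psi_\e$ computed on $\Omega$. Put $g:=G(\cdot,x)-G\nu_x$. Varying $\nu$ shows that $\nu_x=\e\w$ where $g<0$, and $\nu_x=0$ where $g>0$. By the maximum principle, $g\leq0$, and $g$ is the function $g_x^\e$ of $\Omega$. So, on $\Omega$,
$$\cE(a_x^\e)=\psi_\Omega(x)-G\nu_x(x).$$
The function
$$s\mapsto\max_{0\leq\nu\leq\e\w}\big(s^2\psi_\Omega(x)-2sG\nu(x)-\|\nu\|^2\big)$$
vanishes at $0$. By the formula just proved, applied to $\e/s$, its derivative is $2s\,\cE(a_x^{\e/s})$. Integrating proves the claim. Consequently $V$ decreases to $\psi_\e$ as $\Omega$ exhausts $L$.

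Fix coordinate discs $\Delta\Subset\Delta'$. For $x,x'\in\Delta$, put $h:=G(\cdot,x)-G(\cdot,x')$. Then $h$ is bounded in $L^1(\Delta')$ and bounded outside $\Delta'$, uniformly in $x$, $x'$ and large $\Omega$. Indeed, subtract from $h$ a cutoff of its two logarithmic poles. The result has a bounded Laplacian of mean zero supported in $\Delta'$. So it has bounded Dirichlet integral, and hence bounded oscillation on $\overline{\Delta'}$. Also, $h$ has zero flux, so it vanishes somewhere on $\partial\Delta'$. The bounds follow by the maximum principle.

Put $\sigma:=\nu_{x'}-\nu_x$. Since $Q_\nu(x)$ is quadratic in $\nu$ and maximal at $\nu_x$,
$$0\leq V(x')-Q_{\nu_x}(x')\leq2\int h\,d\sigma-\|\sigma\|^2.$$
As $L$ has no Green function, for each $\eta>0$ there is a compactly supported cutoff $\chi$, equal to $1$ on $\Delta'$, with Dirichlet integral at most $\eta$. Take $\Omega\supset\supp\chi$. The Dirichlet integral of $(1-\chi)h$ equals $\int h^2|\nabla\chi|^2$, which is $O(\eta)$. Hence
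$$\Big|\int h\,d\sigma\Big|\leq C\sqrt\eta\,\|\sigma\|+C_\chi\e.$$
It follows that $0\leq V-Q_{\nu_x}\leq C^2\eta+2C_\chi\e$ on $\Delta$.

Finally, $dd^cQ_{\nu_x}=2\beta_\Omega-2\nu_x$, and $0\leq\nu_x\leq\e\w$. Let $\Omega$ exhaust $L$, so that $\beta_\Omega\to\beta_L$. Then let $\e\to0$, and then $\eta\to0$. We get $dd^c\psi_\e\to2\beta_L$ on $\Delta$.
\end{proof}

\section{Reduction modulo primes}

Suppose $X$ and $\cF$ are defined over a number field $K\subset\CC$. We say that $\cF$ is \emph{$p$-closed for almost all primes} if, modulo all but finitely many primes of $K$, the sheaf $T_\cF$ is closed under $p$-th powers, where $p$ is the residue characteristic.

\begin{theorem}\label{arith}
If $\cF$ is purely transcendental and $p$-closed for almost all primes, then case {\rm(2)} of Theorem~\ref{dich} holds. In particular, the leaf through each point outside a pluripolar set carries a nonconstant bounded psh function.
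\end{theorem}

\begin{proof}
Take $A$ defined over $K$. Enlarging $K$, choose an affine open subset of $X^0$ with the following data: a $K$-point $x$, a frame of $A$, \'etale coordinates $u_1,\dots,u_n$ vanishing at $x$, and a frame $\partial_1,\dots,\partial_r$ of $T_\cF$ with $\partial_iu_j=\delta_{ij}$ for $j\leq r$. The $\partial_i$ commute.

Let $z=(z_1,\dots,z_l)$ generate the coordinate ring, and include among the $z_i$ generators of the section ring of $A$. For a sufficiently divisible integer $m$, the ring $R:=\cO_K[1/m][z]$ has the following properties.
\begin{enumerate}
\item It is stable under the $\partial_i$.
\item The Taylor coefficients of degree $j$ of each $z_i$ at $x$, in the coordinates $u$, lie in $m^{-j-1}\cO_K$.
\item If $p\nmid m$, then $p$ is unramified and $\partial_i^pR\subseteq pR$.
\end{enumerate}
The second is Eisenstein's theorem. The third holds because the reduction of $\partial_i^p$ lies in the foliation and kills $u_1,\dots,u_r$. Now
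$$v_p(j!)-\lfloor j/p\rfloor\leq\frac j{p(p-1)}.$$
So, for $p\nmid m$, the operator $\partial^\alpha/\alpha!$ introduces a power of $p$ with exponent at most $|\alpha|/(p(p-1))$ in the denominator, as in \cite{Bo}.

Let $\e\leq1$ and $k=\lceil\e q\rceil$, with $q$ large. Then $kN=O(D)$. This constant and those below are independent of $\e$ and $q$. The space $H_k$ is spanned by monomials in $z$ of degree at most $k$, whose norms are at most $C^k$. By Theorem~\ref{interp}, some $N$ of them have a nonzero Wronskian
$$W=\det(\partial^\alpha s_i/\alpha!).$$
As $W$ is a section of $K_\cF^D\otimes A^{kN}$, its order at $x$ is $O(D)$. Let $c\in K$ be a nonzero Taylor coefficient of that order.

We have $\sum_{|\alpha|\leq q}|\alpha|=rD$, and $\sum_p\log p/(p(p-1))$ converges. So the primes not dividing $m$ contribute at most $C^D$ to the denominator of $c$. The same holds for the primes dividing $m$. Indeed, $v_p(\alpha!)\leq|\alpha|$, and $W\prod\alpha!$ is a polynomial in $z$ of degree $O(D)$ with coefficients in $m^{-O(D)}\cO_K$.

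At each complex embedding, Cauchy's estimates bound the entries of the determinant by $C^{k+|\alpha|}$ on a fixed neighborhood of $x$. Since $\log N!=O(D)$, every conjugate of $c$ has modulus at most $C^D$. The product formula now gives $|c|\geq C^{-D}$. So $|W|\geq C^{-D}$ somewhere in a fixed neighborhood of $x$.

Since $|W|^2\leq\prod\|s_i\|^2\sum|W_I|^2$, we get $\sup_Xw_q\geq-C$. By Hartogs' lemma, $\sup_X\psi_\e^*\geq-C$ for all $\e\leq1$. The proof of Theorem~\ref{dich} then gives case (2). Finally, if $\psi(x')>-\infty$, then $\exp g_{x'}^0$ is nonconstant, bounded and psh.
\end{proof}

A connected complex manifold is \emph{Liouville} if every psh function on it that is bounded above is constant. By \cite{LPT}, we can write $\cF=\pi^{-1}\mathcal G$, where $\pi\colon X\dashrightarrow Y$ is dominant with connected general fibers, and $\mathcal G$ is purely transcendental or of rank zero. The foliation by the fibers of $\pi$ is the \emph{algebraic part} of $\cF$.

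\begin{corollary}\label{bost}
Let $\cF$ be $p$-closed for almost all primes. Let $\mathcal H\subseteq\cF$ be any subfoliation whose leaf through almost every point is Liouville. Then $\mathcal H$ is contained in the algebraic part of $\cF$.
\end{corollary}

\begin{proof}
The algebraic part is canonical. So $\pi$ and $\mathcal G$ can be defined over a number field, with $Y$ smooth and projective. Vector fields of $\mathcal G$ lift generically to $\cF$, and lifting commutes with $p$-th powers. Hence $\mathcal G$ is $p$-closed for almost all primes.

Suppose $\mathcal H$ is not tangent to the fibers of $\pi$. Then $\mathcal G$ has positive rank. Let $X'$ be a dense Zariski open set on which $\cF$ and $\mathcal H$ are regular, $\mathcal H$ is nowhere vertical, and $\pi$ is a submersion into the regular locus of $\mathcal G$.

By Theorem~\ref{arith} and Fubini's theorem, we can choose $x\in X'$ with two properties. The capacity metric of $\mathcal G$ is nonzero at $y:=\pi(x)$. And almost every $\mathcal H$-plaque in the $\cF$-plaque of $x$ lies in a Liouville leaf.

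Removing a proper analytic subset preserves the Liouville property. So $g_y^0\circ\pi$ is constant on almost all of these $\mathcal H$-plaques. Being psh, it is constant on all of them.

Choose a local vector field of $\mathcal H$ that is not vertical at $x$. In the $\cF$-plaque, choose a germ of submanifold through $x$ that is tangent to this field and maps isomorphically onto the $\mathcal G$-plaque of $y$. We see that, in suitable leaf coordinates, $g_y^0$ does not depend on $t_1$. Then $a_y^0$ is invariant under rescaling of $\xi_1$, and \eqref{rule} forces $\cE(a_y^0)=-\infty$. This contradicts the choice of $x$.
\end{proof}

\end{document}
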